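\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{cl}{Claim}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\overline{\mathbb{D}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The stabilization problem for Semmes spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasisymmetric parametrization, Semmes space, Whitehead continuum, Bing double, wild reflection, quasiconformal group}

\begin{abstract}
Let $X_\lambda$ be the decomposition space of $\R^3$ associated with the Whitehead continuum or the Bing double, carrying Semmes's self-similar metric of ratio $\lambda$. The stabilization problem is to decide whether $X_\lambda\times\R^m$ is quasisymmetrically equivalent to $\R^{3+m}$. The known answers are negative and require $\lambda$ to exceed a threshold. We prove that the answer is positive for every $m\geq1$ and all sufficiently small $\lambda$. The same holds for every self-similar decomposition defined by null-homotopic solid tori. As applications, we construct bilipschitz reflections of $\R^n$, $n\geq4$, whose two sides are not simply connected, and a cyclic parabolic quasiconformal group on $S^4$ that is not topologically conjugate to a M\"obius group.
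\end{abstract}

\maketitle

\section{Introduction and main results}

The stabilization problem asks whether a metric space with no quasisymmetric parametrization by a Euclidean space can acquire one after multiplication by $\R^m$. Its standard test cases are the following spaces, which go back to Semmes \cite{Se}. Let $T=(\R/\Z)\times\D$ be the flat solid torus, where $\D$ is the closed unit disk. A \emph{toroidal system} $\varphi$ consists of smooth embeddings
$$\varphi_0:T\to\R^3\quad\mbox{and}\quad\varphi_1,\ldots,\varphi_N:T\to\operatorname{int}T,$$
the last $N\geq1$ of which have disjoint images. Iterating them produces nested solid tori in $\R^3$. Collapse each component of the limiting intersection to a point, and give the $k$th generation of tori the size $\lambda^k$, where $0<\lambda<1$. The result is the \emph{Semmes space} $X_\lambda$. The collapsed components form its \emph{singular set} $\mathcal S$; see Subsection \ref{sec-semmes} for details.

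The two classical examples are the Whitehead system, with $N=1$, and the Bing system, with $N=2$. The Whitehead space is not a manifold. The Bing space is homeomorphic to $\R^3$ \cite{Bi}, but Semmes proved that it is not quasisymmetrically equivalent to $\R^3$ \cite{Se}. On the other hand, Andrews and Rubin \cite{AR} showed that such spaces become homeomorphic to $\R^4$ after multiplication by a line.

Heinonen and Semmes \cite{HS} asked whether stabilization also works in the quasisymmetric category. Heinonen and Wu \cite{HW} found an obstruction for the Whitehead space. Pankka and Wu \cite{PW} extended it to the Bing space and to many other decompositions. These results rest on modulus estimates, and for $m\geq1$ they apply only when $\lambda$ exceeds a positive threshold. To our knowledge the problem has remained open for small $\lambda$, with no positive result for either space.

In this paper we show that stabilization does work for all small $\lambda$, and that a single Euclidean factor suffices. We write $d$ for the product metric of $X_\lambda\times\R^m$ and put $\delta(p)=\dist(p,\mathcal S\times\R^m)$.

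\begin{thm}\label{thm-1}
Let $m\geq1$ and let $\varphi$ be a toroidal system. There exists a constant $\lambda_0=\lambda_0(\varphi,m)>0$ with the following property. If
\begin{enumerate}
\item $\varphi_1,\ldots,\varphi_N$ are null-homotopic in $T$,
\item $0<\lambda\leq\lambda_0$,
\end{enumerate}
then there is a quasisymmetric homeomorphism $F:X_\lambda\times\R^m\to\R^{3+m}$. Moreover, there are $\beta\in(0,1)$ and $C\geq1$ such that for all $p\neq q$,
\begin{equation}\label{main}
\frac1C\leq\frac{|F(p)-F(q)|}{d(p,q)\,\min\{1,\,d(p,q)+\delta(p)\}^{\beta-1}}\leq C.
\end{equation}
\end{thm}

\begin{cor}\label{cor-1}
Let $m\geq1$, and let $X_\lambda$ be the Whitehead space or the Bing space. Then $X_\lambda\times\R^m$ is quasisymmetrically equivalent to $\R^{3+m}$ for all sufficiently small $\lambda$.
\end{cor}

\begin{rem}
By \cite{Se,HW,PW}, neither the condition $m\geq1$ nor the smallness of $\lambda$ can be dropped. We do not determine the value of $\lambda$ at which the answer changes. Nor do we treat the related question of Siebenmann and Sullivan \cite{SS} on double suspensions of homology spheres.
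\end{rem}

Our first application concerns reflections. Bing \cite{Bi} constructed an involution $\mathcal B$ of $\R^3$ that fixes a wild plane and interchanges its two complementary domains, neither of which is simply connected. Freedman and Starbird \cite{FSt} proved that no topological conjugate of Bing's involution of $S^3$ is H\"older continuous, so that none is quasiconformal. This phenomenon disappears after stabilization.

\begin{cor}\label{cor-2}
For every $n\geq4$, the map $\mathcal B\times\id_{\R^{n-3}}$ is topologically conjugate to a bilipschitz involution of $\R^n$. In particular, there is a quasiconformal reflection of $S^n$ in a topological $(n-1)$-sphere whose complementary domains are not simply connected.
\end{cor}

Our second main result is a scale-invariant version of Theorem \ref{thm-1}. Iterating the Whitehead embedding in both directions gives solid tori $T^k\supset T^{k+1}$, $k\in\Z$. Their union is a Whitehead manifold. Give $T^k$ the size $\lambda^k$ and collapse $\bigcap_kT^k$ to a point $o$. We denote the resulting space by $W_\lambda$, and in this case $\delta(p)=\dist(p,\{o\}\times\R^m)$.

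\begin{thm}\label{thm-2}
Let $m\geq1$. For all sufficiently small $\lambda$ there are $\beta\in(0,1)$, $C\geq1$ and a homeomorphism $F_\infty:W_\lambda\times\R^m\to\R^{3+m}$ such that for all $p\neq q$,
\begin{equation}\label{main2}
\frac1C\leq\frac{|F_\infty(p)-F_\infty(q)|}{d(p,q)\,\big(d(p,q)+\delta(p)\big)^{\beta-1}}\leq C.
\end{equation}
\end{thm}

This has a consequence for the quasiconformal groups studied by Gehring and Martin \cite{GM}. Tukia \cite{Tu}, Martin \cite{Ma} and Mayer \cite{May} found parabolic quasiconformal groups that are not quasiconformally conjugate to M\"obius groups; Mayer's are cyclic. Those groups are still topologically conjugate to groups of translations. Freedman and Skora \cite{FSk} found a non-elementary group that is not even topologically conjugate to a M\"obius group. We obtain the stronger failure for parabolic groups.

\begin{cor}\label{cor-3}
For every $n\geq4$ there is a free, proper and uniformly bilipschitz action of $\Z^{n-3}$ on $\R^n$ whose extension to $S^n$ is not topologically conjugate to a M\"obius group. In particular, there is a cyclic parabolic quasiconformal group on $S^4$ with this property.
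\end{cor}

\begin{rem}
The last step of the proof parallels the work of Zhou and Rasila \cite{ZR} on Teichm\"uller's displacement problem, which builds on the uniformization of Bonk, Heinonen and Koskela \cite{BHK}. A map is first controlled only at the quasihyperbolic scale. This control is then promoted to quasisymmetry up to the boundary, and identity boundary values yield bounded displacement. Here the boundary is $\mathcal S\times\R^m$, and $F$ is an infinite composition of maps that are the identity on the boundaries of tubes. We prove the required form of these principles directly.

We borrow two ideas: the shearing and rotation of solid tori from \cite{AR}, and Nash's twists \cite{Na}. What is new is a way of combining them so that the distortion does not grow from one generation to the next; see Lemmas \ref{lem-model} and \ref{lem-sub}.
\end{rem}

Section \ref{sec-2} contains the definitions and two auxiliary constructions. Theorems \ref{thm-1} and \ref{thm-2} are proved in Sections \ref{sec-3} and \ref{sec-4}, respectively, and the corollaries in Section \ref{sec-5}.

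\section{Preliminaries and auxiliary results}\label{sec-2}

\subsection{Notation}
We put $n=3+m$ and $V=T\times\R^m$. Points of $T$ are written $x=(\theta,z)$, and the coordinate in $\R^m$ is called \emph{time}. For $a>0$, we let $T(a)$ be $T$ with the flat metric $a^2d\theta^2+|dz|^2$, so that $T=T(1)$. We fix a smooth function $\chi_0:\D\to[0,1]$ that equals $1$ for $|z|\leq1/2$ and $0$ for $|z|\geq3/4$.

A homeomorphism $F$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(p,q)\leq s\,d(p,q')$ implies $d(Fp,Fq)\leq\eta(s)\,d(Fp,Fq')$.

\subsection{Semmes spaces}\label{sec-semmes}
For a word $w=w_1\cdots w_k$ in the letters $1,\ldots,N$, let $|w|=k$ and
$$\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_k},\qquad T_w=\varphi_0\varphi_w(T),\qquad S_w=T_w\setminus\bigcup_iT_{wi}.$$
The empty word is allowed. Let $Y$ be the union of $\R^3\setminus T_\emptyset$ and all the shells $S_w$. We measure length in $\R^3\setminus T_\emptyset$ by the Euclidean metric. In $S_w$ we use $\lambda^{|w|}$ times the flat metric of $T$, transported by $\varphi_0\varphi_w$.

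\begin{defn}
The space $X_\lambda$ is the completion of $Y$ in the resulting length metric, and $\mathcal S=X_\lambda\setminus Y$.
\end{defn}

Replacing the flat metric by another Riemannian metric on $T$ changes this metric only by a bounded factor. In \cite{Se,HW,PW} the self-similar metrics are realized by embeddings into Euclidean spaces; we use the intrinsic description.

The closure of the model shell $T\setminus\bigcup_i\varphi_i(T)$ is compact and connected, and its boundary components lie at positive distance from each other. Summing a geometric series, we find a constant $C=C(\varphi,\lambda)$ such that
\begin{enumerate}
\item[(S1)] $T_w\cap Y$ has diameter at most $C\lambda^{|w|}$;
\item[(S2)] every path in $Y$ from $\partial T_w$ to some $T_{wi}$ has length at least $\lambda^{|w|}/C$.
\end{enumerate}
Hence the points of $\mathcal S$ correspond to infinite words, and $X_\lambda$ is the decomposition space described in the introduction. The space $W_\lambda$ is defined in the same way from the shells $T^k\setminus T^{k+1}$, $k\in\Z$.

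\subsection{Regular maps and moves}
\begin{defn}
Let $A\geq1$. A smooth embedding $f$ between flat manifolds of the same dimension is \emph{$A$-regular} if
$$|v|/A\leq|Df\,v|\leq A|v|\quad\mbox{and}\quad|D^2f|\leq A$$
at every point and for every tangent vector $v$. A \emph{move} is a diffeomorphism of $T\times\R^k$, $k\geq0$, that is the identity on $\{|z|\geq1-\eps\}$ for some $\eps>0$. A move of $T\times\R$ is \emph{periodic} if it commutes with a nonzero translation in time.
\end{defn}

A composition of two regular maps is regular, with a constant depending only on their constants. A periodic move is $B$-regular for some $B$. Every point of $V$ is within distance $1$ of $\partial V$, where a move is the identity. Therefore
\begin{equation}\label{disp}
\mbox{a $B$-regular move displaces each point by at most $B+1$.}
\end{equation}
If $h$ is a move and $\Psi(x,t)=(\varphi_w(x),Mt)$ with $M$ linear and invertible, then $\Psi h\Psi^{-1}$ extends by the identity to a move. We say that $h$ has been \emph{transplanted} by $\Psi$.

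\subsection{Stretching a toroidal system}
\begin{lem}\label{lem-stretch}
There are a constant $A_1=A_1(\varphi)$ and a smooth family of moves $k_a$ of $T$, $a\geq1/2$, such that each map
$$\varphi_i^a:=k_a\circ\varphi_i:T(a)\to T(a)$$
is $A_1$-regular and has its image in $\{|z|<1/2\}$.
\end{lem}

\begin{proof}
We first change $\varphi_1,\ldots,\varphi_N$ by an isotopy through disjoint embeddings. Push their images into $\{|z|<1/2\}$. Make each core curve meet the disk $\{\theta=0\}$, and run parallel to the $\theta$-direction near that disk. Then shrink the solid tori to thin tubular neighborhoods of their cores. In this way we obtain an arc $J\subset\R/\Z$ such that each $\varphi_i^{-1}(J\times\D)$ is a union of $q_i\geq1$ disjoint cylinders $J_{il}\times\D$, on which
$$\varphi_i(\theta,z)=(c_{il}\pm\theta,\ \phi_{il}(z)).$$

Choose a smooth function $\chi\geq0$ with integral $1$, supported in the interior of $J$. For $b\geq1$, define diffeomorphisms
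$$f_b:\R/\Z\to\R/b\Z,\qquad g_{b,i}:\R/\Z\to\R/\ell_i\Z,\qquad\ell_i=1+q_i(b-1),$$
as follows. Both fix $0$, and $f_b'=1+(b-1)\chi$. On $J_{il}$ we put $g_{b,i}'(\theta)=f_b'(c_{il}\pm\theta)$, and elsewhere $g_{b,i}'=1$.

Consider the map $(f_b\times\id)\circ\varphi_i\circ(g_{b,i}^{-1}\times\id)$. On the stretched cylinders it has the form $(\theta,z)\mapsto(c\pm\theta,\phi_{il}(z))$. Elsewhere it agrees locally with $\varphi_i$, up to translations in $\theta$. So it is regular with a constant independent of $b$.

Now take $b=2a$, and rescale both circles linearly to $\R/\Z$. Since $1\leq\ell_i/b\leq q_i$, the resulting maps $\varphi_i^a:T(a)\to T(a)$ are uniformly regular. They have disjoint images, depend smoothly on $a$, and are isotopic to the original system. The isotopy extension theorem provides the family $k_a$.
\end{proof}

\subsection{Removing distortion along the core}
In this subsection we write points of $V$ as $(y,z)$, where $y=(y_0,\ldots,y_m)\in(\R/\Z)\times\R^m$. The \emph{core} of $V$ is the set $\{z=0\}$.

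\begin{lem}\label{lem-nash}
For every $A\geq1$ there are $\kappa,B\geq1$, depending only on $A$ and $m$, with the following property. For each $A$-regular $E:V\to\R^n$ there is a $B$-regular move $h$ such that at all points of the core,
$$\kappa|v|/2\leq|D(E\circ h)v|\leq2\kappa|v|.$$
\end{lem}

\begin{proof}
We use two operations.

\smallskip
\emph{Framing.} Let $\gamma\geq1$ and $\eta>0$. Project $\partial_{z_1}E$ and $\partial_{z_2}E$ at $(y,0)$ onto the normal plane of the image of the core, and apply the Gram--Schmidt process. This gives a linear isometry $\mathbf n_y$ of $\R^2$ onto that plane. We claim that there is a move $h$ that fixes the core pointwise and satisfies
\begin{equation}\label{frame}
\big|D(E\circ h)_{(y,0)}(v,w)-DE_{(y,0)}(v,0)-\gamma\,\mathbf n_y(w)\big|\leq\eta|w|,
\end{equation}
and whose regularity constant depends only on $A,m,\gamma,\eta$.

Define a matrix $G(y)$ by $G(v,0)=(v,0)$ and $DE_{(y,0)}G(0,w)=\gamma\,\mathbf n_y(w)$. It is upper triangular, with diagonal entries that are positive and bounded away from zero. It is bounded and Lipschitz in $y$. All these bounds depend only on $A,m,\gamma$. Mollifying at a fixed small scale, we obtain $\widetilde G$ with the same properties, with $|\widetilde G-G|\leq\eta/A$, and with uniformly bounded derivatives of each order.

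The matrices $G_s=(1-s)I+s\widetilde G$, $0\leq s\leq1$, have uniformly bounded inverses. Let $h$ be the time-one map of the time-dependent vector field
$$\chi_0(z)\,(\widetilde G(y)-I)\,G_s(y)^{-1}(0,z).$$
The field has uniformly bounded derivatives and vanishes on the core. Its differential there is $\dot G_sG_s^{-1}$, because this matrix annihilates the vectors $(v,0)$. Hence $Dh=\widetilde G$ on the core, and \eqref{frame} follows.

\smallskip
\emph{Twisting.} Put $\kappa^2=10(A^2+m+1)$ and fix $j\in\{0,\ldots,m\}$. Apply the framing operation with $\gamma=1$, and call the result $E_1$. For large $\nu\in2\pi\Z$, let $h$ be the time-one map of the vector field
$$\chi_0(z)\,\kappa\nu^{-1}\big(0,(\cos\nu y_j,\sin\nu y_j)\big).$$
Near the core, $h$ translates each disk $\{y\}\times\D$. With $e=(-\sin\nu y_j,\cos\nu y_j)$, we obtain
$$D(E_1\circ h)_{(y,0)}(v,0)=(DE_1)_{h(y,0)}(v,\kappa v_je).$$
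The point $h(y,0)$ is at distance $\kappa/\nu$ from $(y,0)$. So by \eqref{frame} the right side differs from the orthogonal sum
$$DE_{(y,0)}(v,0)+\kappa v_j\mathbf n_y(e)$$
by at most $(\kappa\eta+C/\nu)|v|$, where $C$ depends only on $\kappa$ and the regularity constant of $E_1$. Choose first $\eta$ small and then $\nu$ large. Then the metric induced on the core changes by $\kappa^2dy_j^2$, up to an error of at most $|dy|^2$. These choices depend only on $m$, $\kappa$ and the regularity constant of $E$.

\smallskip
Perform the twisting for $j=0,\ldots,m$ in turn, keeping $\kappa$ fixed. The initial metric on the core is at most $A^2|dy|^2$. So the final one lies between $0.9\kappa^2|dy|^2$ and $1.1\kappa^2|dy|^2$. A last framing operation, with $\gamma=\kappa$ and $\eta=1/10$, completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-1}}\label{sec-3}

The standing assumptions of this section are that $m\geq1$ and that $\varphi_1,\ldots,\varphi_N$ are null-homotopic. The maps $\varphi_i^a$ of Lemma \ref{lem-stretch} therefore have lifts
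$$(\alpha_i^a,\zeta_i^a):T\to\R\times\D,$$
which we choose to depend smoothly on $a$.

\smallskip
\textbf{Outline of the proof.} The main step is to place the tubes $\varphi_w(T)\times\R^m$ inside a regularly embedded copy of $V$, so that they look like much smaller copies of $V$ with the \emph{same} regularity constant. Lemma \ref{lem-nash} removes the inherited distortion, but only in a very thin neighborhood of the core. We must therefore fit the new tubes into an arbitrarily thin neighborhood of the core, with a constant independent of its thickness.

Winding a tube in a tight helix, as in \cite{AR}, makes its cross-sections short. A helix that always turns the same way cannot be untwisted near $\partial V$ with bounded derivatives. So the helix has to reverse periodically, and the cross-sections stay long where it reverses. We shorten these by a second helix in the next generation, a quarter of a period out of phase with the first.

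\subsection{The model re-embedding}
\begin{lem}\label{lem-model}
There is a constant $A_2=A_2(\varphi)$ such that for every $P\geq1$ there is a periodic move $h$ of $T\times\R$ for which all the maps
$$T\times\R\to T(P)\times\R,\qquad(x,s)\mapsto h\big(\varphi_i\varphi_j(x),\,s/P\big),$$
are $A_2$-regular and have their images in $\{|z|<1/2\}$.
\end{lem}

\begin{proof}
We begin with a single helix. Let $L>0$ and $u$ be smooth functions on $\R$ with a common period $\Pi$, such that
\begin{equation}\label{data}
\int_0^\Pi u=0\qquad\mbox{and}\qquad a:=(L^{-2}+u^2)^{-1/2}\geq\frac12.
\end{equation}
Here $L$ is the circumference of the outer torus, $u$ is the speed of rotation, and $a$ will be the distance between successive turns. Put
$$\omega=L/a=\sqrt{1+L^2u^2},\qquad\Pi'=\int_0^\Pi\omega.$$
Let $\tau$ be the inverse of $r\mapsto\int_0^r\omega$. Then $\tau'=1/\omega(\tau)$, and adding $\Pi'$ to the argument of $\tau$ adds $\Pi$ to its value. For $\eps>0$ the function $\psi(t)=\eps^{-1}\int_0^{\eps t}u$ has period $\Pi/\eps$. Define $G_{i,\eps}:T\times\R\to T\times\R$ by
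$$G_{i,\eps}(x,s)=\big(\alpha_i^{a(\eps t)}(x)-\psi(t),\ \zeta_i^{a(\eps t)}(x),\ t\big),$$
where
$$t=t_i(x,s)=\frac r\eps+a(r)^2u(r)\,\alpha_i^{a(r)}(x),\qquad r=\tau(\eps s).$$

\begin{cl}\label{cl-1}
For all small $\eps$ there is a move $h$, commuting with translation by $\Pi/\eps$, such that $G_{i,\eps}(x,s)=h(\varphi_i(x),s\Pi/\Pi')$ for all $i$.
\end{cl}

We have $\partial_st_i=(1+O(\eps))/\omega(r)>0$. Define $f$ on $\bigcup_i\varphi_i(T)\times\R$ by
$$t+f(\varphi_i(x),t)=t_i(x,t\Pi'/\Pi).$$
Then $f$ has period $\Pi/\eps$ in $t$, and $1+\partial_tf>0$. Extend $f$ smoothly and periodically to $T\times\R$. Multiply it by a cutoff function of $x$, with values in $[0,1]$, that equals $1$ on $\bigcup_i\varphi_i(T)$ and is supported sufficiently near this set. The inequality $1+\partial_tf>0$ then holds everywhere. Take $h$ to be the composition of the following three periodic moves, applied in the order listed:
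\begin{gather*}
(x,t)\mapsto(x,t+f(x,t)),\qquad(x,t)\mapsto(k_{a(\eps t)}(x),t),\\
(\theta,z,t)\mapsto(\theta-\chi_0(z)\psi(t),z,t).
\end{gather*}
This proves Claim \ref{cl-1}.

\begin{cl}\label{cl-2}
Suppose that $\eps_k\to0$, that $r_k:=\tau(\eps_ks_k)\to r$, and that $\psi(r_k/\eps_k)$ converges in $\R/\Z$, where $\psi$ is formed with $\eps=\eps_k$. Then the maps
$$(x,s)\mapsto G_{i,\eps_k}(x,s_k+s)-(0,0,r_k/\eps_k)$$
converge smoothly on compact sets to an $A_1$-regular map
$$T(a(r))\times\R\to T(L(r))\times\R.$$
\end{cl}

On compact sets we have the smooth convergence
$$\frac{\tau(\eps_ks_k+\eps_ks)-r_k}{\eps_k}\to\frac s{\omega(r)},\qquad\psi(r_k/\eps_k+t)-\psi(r_k/\eps_k)\to u(r)t.$$
Evaluate $L,u,a,\omega$ at $r$, and write $\alpha=\alpha_i^a$ and $\zeta=\zeta_i^a$. Up to a rotation in $\theta$, the limit map is
$$(x,s)\mapsto(\alpha(x)-ut,\ \zeta(x),\ t),\qquad t=s/\omega+a^2u\,\alpha(x).$$
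Use the Euclidean coordinates $(L\theta,t)$ on the target, and consider the orthonormal vectors
$$e_1=(1,Lu)/\omega,\qquad e_2=(-Lu,1)/\omega.$$
Since $L(1-a^2u^2)=a/\omega$ and $a^2u=aLu/\omega$, we have
$$\big(L(\alpha-ut),\,t\big)=a\alpha\,e_1+s\,e_2.$$
So the limit is the product of the lift of $\varphi_i^a:T(a)\to T(a)$ with $\id_\R$, followed by a local isometry. It is injective because $\varphi_i^a$ is. Claim \ref{cl-2} now follows from Lemma \ref{lem-stretch}.

\smallskip
We apply this construction twice, distinguishing the two sets of data by the indices $1$ and $2$. First take
$$\Pi_1=1,\qquad L_1=P,\qquad u_1(r)=\cos2\pi r.$$
Then $a_1\geq2^{-1/2}$, so \eqref{data} holds. Next take
$$\Pi_2=\Pi_1',\qquad L_2=a_1\circ\tau_1,\qquad u_2=\sin(2\pi\tau_1).$$
As $\omega_1$ has period $1/2$,
$$\int_0^{\Pi_2}u_2=\int_0^1\sin(2\pi r)\,\omega_1(r)\,dr=0.$$
The choice of phase gives
\begin{equation}\label{phase}
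a_2^{-2}=P^{-2}+\cos^2(2\pi\tau_1)+\sin^2(2\pi\tau_1)=1+P^{-2}.
\end{equation}
Thus $a_2$ is a constant in $[2^{-1/2},1]$, and \eqref{data} holds again. Moreover,
$$\Pi_2'=\frac1{a_2}\int_0^1a_1\omega_1\,dr=\frac P{a_2}.$$

Let $H_{ij,\eps}=G^1_{i,\eps}\circ G^2_{j,\eps}$. For small $\eps$, Claim \ref{cl-1} provides two moves $h_1$ and $h_2$. Transplant $h_2$ by each of the maps $(x,s)\mapsto(\varphi_i(x),s/\Pi_1')$, and follow the result by $h_1$. We obtain a move $h$, of period $1/\eps$, such that
$$H_{ij,\eps}(x,s)=h\big(\varphi_i\varphi_j(x),\,a_2s/P\big).$$

Keep $P$ fixed, and consider sequences $\eps_k\to0$ and $s_k\in\R$. By periodicity we may assume that $\eps_ks_k$ is bounded. Pass to a subsequence along which Claim \ref{cl-2} applies to $G^2$ at $s_k$, with limit parameter $r$, and to $G^1$ at $\tau_2(\eps_ks_k)/\eps_k$, with limit parameter $\tau_1(r)$. Since $L_2(r)=a_1(\tau_1(r))$, the recentered maps $H_{ij,\eps_k}$ converge to a composition of two $A_1$-regular maps
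$$T(a_2)\times\R\longrightarrow T(L_2(r))\times\R\longrightarrow T(P)\times\R.$$
This composition is $A'$-regular, where $A'$ depends only on $A_1$.

It follows that $H_{ij,\eps}:T(a_2)\times\R\to T(P)\times\R$ is $2A'$-regular for all small $\eps$. Otherwise, points at which the bounds fail would give a sequence contradicting this convergence. Finally, replacing $T(a_2)$ by $T$ and $s$ by $s/a_2$ changes the constant by a bounded factor, because of \eqref{phase}.
\end{proof}

\subsection{Subdivision without loss of regularity}
Fix $A\geq4A_2$ so that $\varphi_0\times\id:V\to\R^n$ is $A$-regular. Let $\kappa$ be the constant that Lemma \ref{lem-nash} associates with $A$.

\begin{lem}\label{lem-sub}
There is $P_0>\kappa$ with the following property. Let $P\geq P_0$, and put
$$\Lambda=P^{-m-1},\qquad\mu=(\kappa/P)^m.$$
Then there is a constant $B$ such that every $A$-regular $E:V\to\R^n$ admits a $B$-regular move $h$ for which all the maps
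$$(x,s)\mapsto\mu^{-1}E\big(h(\varphi_v(x),\Lambda s)\big),\qquad|v|=2m,$$
are again $A$-regular.
\end{lem}

\begin{proof}
Fix $l\in\{1,\ldots,m\}$, and let $M_l$ be the diagonal matrix whose $l$th entry is $P^{-2}$ and whose other entries are $P^{-1}$. We first find a move $h$, with regularity constant independent of $E$, such that the maps
\begin{equation}\label{child}
\widetilde E(x,s)=\frac P\kappa\,E\big(h(\varphi_i\varphi_j(x),M_ls)\big)
\end{equation}
are $A$-regular.

Let $h'$ be the move of Lemma \ref{lem-nash} and put $E'=E\circ h'$. This map is $B'$-regular with $B'=B'(A,m)$. If $P\geq4B'/\kappa$, then
\begin{equation}\label{near}
\kappa|v|/4\leq|DE'\,v|\leq3\kappa|v|\qquad\mbox{on }\{|z|\leq1/P\}.
\end{equation}

Let the move of Lemma \ref{lem-model} act on $T$ and the $l$th time coordinate, leaving the other time coordinates fixed. This gives $A_2$-regular maps $G_{ij}:V\to T(P)\times\R^m$. The affine map
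$$Q:T(P)\times\R^m\to V,\qquad Q(\theta,z,t)=(\theta,z/P,t/P),$$
multiplies all lengths by $1/P$. Conjugate the move just used by $(x,t)\mapsto(x,t/P)$. Follow it by a move that agrees with $(\theta,z,t)\mapsto(\theta,z/P,t)$ on $\{|z|\leq1/2\}$ and acts only on $z$. We obtain a regular move $h''$, independent of $E$, such that
$$h''(\varphi_i\varphi_j(x),M_ls)=Q\circ G_{ij}(x,s).$$

With $h=h'\circ h''$, the map \eqref{child} is $(P/\kappa)\,E'\circ Q\circ G_{ij}$. By \eqref{near},
$$\frac{|v|}{4A_2}\leq|D\widetilde E\,v|\leq3A_2|v|,\qquad|D^2\widetilde E|\leq\frac{B'A_2^2}{\kappa P}+3A_2.$$
So $\widetilde E$ is $4A_2$-regular, and hence $A$-regular, once $P\geq B'A_2/\kappa$. Choose $P_0>\kappa$ to satisfy both lower bounds on $P$.

Apply this step to $E$ with $l=1$, then to each of the resulting maps with $l=2$, and so on up to $l=m$. Transplant the moves back to $V$ and compose them. Since $M_1\cdots M_m=\Lambda I$, the composition has the required property.
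\end{proof}

\subsection{Construction of $F$}
Put $\lambda_0=P_0^{-(m+1)/(2m)}$. For $0<\lambda\leq\lambda_0$, choose $P\geq P_0$ so that $\Lambda=\lambda^{2m}$. We have $\Lambda<\mu<1$, and so $\mu=\Lambda^\beta$ for some $\beta\in(0,1)$. From now on, $C$ and $c$ denote large and small positive constants that depend only on $\varphi$, $m$ and $\lambda$.

A \emph{tube of order $k$} is a set $T_w\times\R^m$ with $|w|=2mk$. It is parametrized by
$$\Psi_w:V\to T_w\times\R^m,\qquad\Psi_w(x,t)=(\varphi_0\varphi_w(x),\Lambda^kt).$$
Removing from it the tubes of order $k+1$ leaves a \emph{layer of order $k$}.

We construct diffeomorphisms $F_k$ of $\R^n$ such that
$$E_w:=\mu^{-k}F_k\circ\Psi_w\quad\mbox{is $A$-regular whenever }|w|=2mk.$$
Let $F_0=\id$. Given $F_k$, let $h_w$ be the move that Lemma \ref{lem-sub} associates with $E_w$. Define $g_k=\Psi_wh_w\Psi_w^{-1}$ on each tube of order $k$, and $g_k=\id$ elsewhere. Then $F_{k+1}=F_k\circ g_k$ has the required property.

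The sequence $F_k$ is eventually constant near each point of $Y\times\R^m$. Its limit $F$ is a diffeomorphism of $Y\times\R^m$ onto $\R^n\setminus\Sigma$, where
$$\Sigma=\bigcap_k\bigcup_{|w|=2mk}U_w,\qquad U_w=F_k(T_w\times\R^m)=\mu^kE_w(V).$$
Every point of $U_w$ lies within distance $A\mu^k$ of $\partial U_w$, which is disjoint from $\Sigma$. Hence $\R^n\setminus\Sigma$ is dense. We record three properties of $F$.

\smallskip
$(a)$ On a layer of order $k$, the map $F$ multiplies lengths by a factor between $c(\mu/\Lambda)^k$ and $C(\mu/\Lambda)^k$. Outside the tube of order $0$ it is the identity.

Indeed, on such a layer $F=\mu^kE_wh_w\Psi_w^{-1}$, and $\Psi_w$ multiplies lengths by a factor comparable to $\Lambda^k$.

\smallskip
$(b)$ A path that crosses a layer of order $k$, from its outer to its inner boundary, has length at least $c\Lambda^k$. A path in $\R^n$ that crosses the image of this layer has length at least $c\mu^k$.

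This follows from (S2) and $(a)$.

\smallskip
$(c)$ If $p=(x,t)\in Y\times\R^m$ lies in the tube $T_w\times\R^m$ of order $k$, then $F(p)=\mu^kE_w(x',t')$ for some $(x',t')\in V$ with $|t'-\Lambda^{-k}t|\leq C$.

Indeed, $F(p)=F_kg_kg_{k+1}\cdots g_j(p)$ for large $j$. Each $g_i$ with $i\geq k$ preserves this tube. By \eqref{disp}, it changes the time coordinate by at most $(B+1)\Lambda^i$. These displacements add up to at most $C\Lambda^k$.

\subsection{Proof of \eqref{main}}
Let $p,q\in Y\times\R^m$, and write
$$r=d(p,q),\qquad R=|F(p)-F(q)|.$$
Let $\ell$ be the largest order of a tube containing $p$, with $\ell=0$ if there is none. Put $\rho=\Lambda^\ell$. By (S1) and (S2), $\rho$ is comparable to $\min\{1,\delta(p)\}$. We compare $r$ and $R$ in three ranges.

\smallskip
\emph{Small distances.} By $(b)$, a path from $p$ of length at most $2c\Lambda^\ell$ stays in layers of orders $\ell-1$, $\ell$ and $\ell+1$, or outside all the tubes when $\ell=0$. In the same way, a segment from $F(p)$ of length at most $c\mu^\ell$ stays in the images of these sets. So $(a)$ gives
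\begin{equation}\label{small}
r\leq c\rho\ \Longrightarrow\ R\leq C\rho^{\beta-1}r,\qquad R\leq c\rho^\beta\ \Longrightarrow\ r\leq C\rho^{1-\beta}R.
\end{equation}

\smallskip
\emph{Large distances.} By $(c)$ with $k=0$, the map $F$ displaces points of $\R^n$ by a bounded amount. By (S1), $1+r$ is comparable to $1+|p-q|$. Therefore
\begin{equation}\label{large}
R\leq C(1+r),\qquad r\leq C(1+R).
\end{equation}

\smallskip
\emph{Intermediate distances.} We claim that for $0\leq k\leq\ell$,
\begin{equation}\label{mid}
r\leq c\Lambda^k\ \Longrightarrow\ R\leq C\mu^k,\qquad R\leq c\mu^k\ \Longrightarrow\ r\leq C\Lambda^k.
\end{equation}
For $k=0$ this follows from \eqref{large}. Let $k\geq1$, and let $T_w\times\R^m$ be the tube of order $k-1$ that contains $p$.

Suppose that $r\leq c\Lambda^k$. By $(b)$, the point $q$ lies in the same tube. By $(c)$, the points $F(p)$ and $F(q)$ are the images under $\mu^{k-1}E_w$ of two points of $V$ at distance at most $C$. Hence $R\leq C\mu^k$.

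Suppose instead that $R\leq c\mu^k$. By $(b)$, the segment from $F(p)$ to $F(q)$ lies in $U_w$. In particular, $q\in T_w\times\R^m$. The preimage of the segment under $\mu^{k-1}E_w$ has length at most $A$. So by $(c)$ the time coordinates of $p$ and $q$ differ by at most $C\Lambda^k$. Together with (S1), this gives $r\leq C\Lambda^k$ and proves \eqref{mid}.

\smallskip
Now define an increasing homeomorphism $\Phi_p$ of $[0,\infty)$ by
$$\Phi_p(r)=\begin{cases}\rho^{\beta-1}r,&r\leq\rho,\\ r^\beta,&\rho\leq r\leq1,\\ r,&r\geq1.\end{cases}$$
It satisfies
\begin{equation}\label{phi}
r\leq\Phi_p(r)\leq\max\{r,r^\beta\},\qquad\Phi_p(sr)\leq\max\{s,s^\beta\}\,\Phi_p(r).
\end{equation}
We have $R\leq C\Phi_p(r)$. For $r\leq c\rho$ this is \eqref{small}, and for $r>c$ it is \eqref{large}. In the remaining range, apply \eqref{mid} with the integer $k\leq\ell$ for which $c\Lambda^{k+1}<r\leq c\Lambda^k$. The second halves of the same three statements give $r\leq C\Phi_p^{-1}(R)$ in the same way. By \eqref{phi}, we conclude that
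$$c\,\Phi_p(r)\leq R\leq C\,\Phi_p(r).$$
This is \eqref{main} for $p,q\in Y\times\R^m$.

By \eqref{phi}, both $F$ and $F^{-1}$ are uniformly continuous. Hence $F$ extends to a homeomorphism between the completions, which are $X_\lambda\times\R^m$ and $\R^n$. The estimate \eqref{main} extends by continuity. The last inequality of \eqref{phi} remains valid at singular points, with $\rho=0$. It shows that $F$ is quasisymmetric with $\eta(s)=C\max\{s,s^\beta\}$. \qed

\section{Proof of Theorem \ref{thm-2}}\label{sec-4}

Let $\varphi$ be the Whitehead system and let $\lambda\leq\lambda_0$. Let $F$ and $\beta$ be given by Theorem \ref{thm-1}. We denote the singular points of $X_\lambda$ and $W_\lambda$ both by $o$, and we translate $F$ so that $F(o,0)=0$. Closed bounded subsets of $W_\lambda$ are compact, by the analogues of (S1) and (S2).

For $j\geq1$ there is a natural identification $\iota_j$ of the part of $W_\lambda$ bounded by $\partial T^{-j}$ with the part of $X_\lambda$ bounded by $\partial T_\emptyset$. It multiplies the lengths of paths by $\lambda^j$. Put
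$$I_j(x,t)=(\iota_j(x),\lambda^jt),\qquad f_j=\lambda^{-\beta j}F\circ I_j.$$
Let $K$ be a bounded subset of $W_\lambda\times\R^m$. When $j$ is large, (S2) shows that nearly shortest paths between points of $K$, or of $I_j(K)$, stay in the identified parts. Thus $I_j$ multiplies both $d$ and $\delta$ on $K$ by exactly $\lambda^j$.

It follows from \eqref{main} that, for large $j$, the map $f_j$ satisfies \eqref{main2} on $K$ with a constant independent of $j$ and $K$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a map $F_\infty$ satisfying \eqref{main2}. In particular, $F_\infty$ is an embedding.

To see that it is onto, let $y\in\R^n$. By \eqref{main}, for large $j$ the point $F^{-1}(\lambda^{\beta j}y)$ lies within distance $C\lambda^j|y|^{1/\beta}$ of $(o,0)$. So it equals $I_j(p_j)$ for a bounded sequence $p_j$. Since $f_j(p_j)=y$, any accumulation point $p$ along our subsequence satisfies $F_\infty(p)=y$. \qed

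\section{Proofs of Corollaries \ref{cor-1}, \ref{cor-2} and \ref{cor-3}}\label{sec-5}

We shall use the following consequence of \eqref{main}. If $\gamma$ is an isometry of $X_\lambda\times\R^m$ that preserves $\delta$, then $F\gamma F^{-1}$ is $C^2$-bilipschitz. By \eqref{main2}, the same is true for $W_\lambda\times\R^m$ and $F_\infty$.

\subsection{Proof of Corollary \ref{cor-1}}
In both systems the inner solid tori are null-homotopic in the outer one. So Theorem \ref{thm-1} applies. \qed

\subsection{Proof of Corollary \ref{cor-2}}
Let $\sigma(\theta,z)=(-\theta,z)$. The Bing system can be chosen so that $\varphi_1$ and $\varphi_2$ commute with $\sigma$, and so that $\varphi_0$ intertwines $\sigma$ with a reflection of $\R^3$ in a plane. Bing's theorem \cite{Bi} states that the decomposition space is homeomorphic to $\R^3$. It also states that the induced involution $\mathcal B$ fixes a topological plane and interchanges its two complementary domains, which are not simply connected.

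Since $\sigma$ is an isometry of $T$, the map $\mathcal B$ is an isometry of $X_\lambda$ preserving $\mathcal S$. Take $m=n-3$ and $\lambda\leq\lambda_0$. Then $F\circ(\mathcal B\times\id)\circ F^{-1}$ is a bilipschitz involution of $\R^n$. Its fixed set is closed and homeomorphic to $\R^{n-1}$. Its two complementary domains are homeomorphic to the products of those of $\mathcal B$ with $\R^m$, so they are not simply connected. Adding the point at infinity gives the required quasiconformal reflection of $S^n$. \qed

\subsection{Proof of Corollary \ref{cor-3}}
Let $m=n-3$, and let $\Z^m$ act on $W_\lambda\times\R^m$ by translations in time. Conjugating by $F_\infty$ gives a free, proper and uniformly bilipschitz action on $\R^n$. Its orbit space is
$$M=W_\lambda\times(\R/\Z)^m.$$

Suppose that the extension of this action to $S^n$ is topologically conjugate to a M\"obius group $\Gamma$. After a further conjugation, $\Gamma$ fixes $\infty$ and acts freely and properly on $\R^n$. A similarity without fixed points is an isometry, so $\Gamma$ is a discrete group of Euclidean isometries. By Bieberbach's theorem, it acts cocompactly on an invariant affine subspace, whose dimension must be $m$. Hence $M$ is homeomorphic to a vector bundle of rank $3$ over a closed manifold.

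In such a bundle, the complement of a closed disk bundle has the same fundamental group as the total space. So $M$ has the following property.
\begin{enumerate}
\item[$(*)$] For every compact $K\subset M$ there is a compact $K'\supset K$ such that each loop in $M\setminus K'$ that is null-homotopic in $M$ is also null-homotopic in $M\setminus K$.
\end{enumerate}

Let $K$ be the image of $T^0\times(\R/\Z)^m$ in $M$, and let $K'$ be any compact set containing it. For large $j$, a meridian of $T^{-j}$ gives a loop in $M\setminus K'$ that is null-homotopic in $M$. Each closed shell between $\partial T^k$ and $\partial T^{k+1}$ is the exterior of the Whitehead link, whose two boundary tori are incompressible. By van Kampen's theorem, $\pi_1(\partial T^{-j})$ injects into the fundamental group of the complement of $T^0$. Thus the loop is not null-homotopic in $M\setminus K$. This contradicts $(*)$. \qed

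\end{document}
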